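\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\P{\mathbb P}\def\E{\mathbb E}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\sH{\mathsf H}\def\sV{\mathsf V}
\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cA{\mathcal A}\def\cP{\mathcal P}\def\cW{\mathcal W}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\KL}{KL}

\title{Metastability for an irreversible probabilistic cellular automaton:
escape time and absence of critical droplets up to the critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Under a reversible dynamics, a phase disfavoured by an external field is eventually destroyed by a critical droplet. Toom proved that an irreversible cellular automaton can keep such a phase alive for ever when the noise is very weak, and simulations suggest that this persists throughout the ordered region. We prove that it does for the heat--bath north--east--centre automaton, which at zero field preserves the Ising states of the triangular lattice. At every subcritical temperature both phases survive all small perturbations of the rule, droplets of any size disappear in linear time, and each phase is approached exponentially fast. On a torus of side $L$ the escape time from the disfavoured phase is $e^{\Theta(L)}$. The threshold for this behaviour is exactly the Ising critical point.
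\end{abstract}

\section{Introduction}

This paper concerns the fate of a metastable state when the dynamics violates detailed balance. The classical scenario at a first order transition has three ingredients: a long but finite escape time, a critical droplet that must be created, and a typical way in which this droplet forms and grows.

For reversible dynamics the scenario has been confirmed by the pathwise approach \cite{CGOV,OV} and by potential theory \cite{BdH}. It holds far beyond the low temperature limit. Schonmann and Shlosman \cite{SS} proved that, for Glauber dynamics on $\Z^2$ at any subcritical temperature, the minus phase in a small field $h>0$ lives for a time $e^{(\lambda_c+o(1))/h}$. Cirillo, Nardi and Sohier \cite{CNS} removed reversibility for chains with rare transitions on a fixed finite space, with probabilistic cellular automata (PCA) as the intended application. In their theory the Hamiltonian is replaced by the zero temperature exponent of the invariant measure. It is natural to ask what remains of this picture for an irreversible PCA at fixed temperature and in large volume.

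At very weak noise it can fail completely. By a theorem of Toom \cite{Toom}, both homogeneous states of the north--east--centre majority rule are stable under weak noise, even biased noise. Bennett and Grinstein \cite{BG} found numerically that the two--phase region has positive width in the bias all the way to the critical point. Toom's theorem has been reproved, quantified and extended many times \cite{BS,LMS,BrG,Gacs,dMP,SST,CL}, always by perturbing a noiseless dynamics. We know of no proof of stability up to a critical point for a PCA with positive transition probabilities.

We give such a proof for the heat--bath version of Toom's rule, with arbitrary ferromagnetic couplings. Whenever this automaton has two phases, it keeps them under every small perturbation, and there is no critical droplet. The stationary measures at zero field are ordinary Ising states, so they do not determine whether a small field produces metastability. The automaton also relaxes exponentially fast in each phase and erases droplets in linear time. In comparison, Glauber dynamics on $\Z^2$ has no spectral gap in a pure phase \cite{BM}, and polynomial mixing with plus boundary conditions was proved only recently \cite{GG}.

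The invariance of the Ising states is not new. The use of the star--triangle relation to solve automata goes back to Domany \cite{Dom}. For two equal couplings our automaton is the one studied in \cite{LS,DSS}, where \cite{DSS} treats couplings that depend on the volume. Its continuous time analogue is the directed Ising model \cite{Kun,GB}, in which ballistic coarsening was observed at zero temperature \cite{GP}.

The difficulty is the absence of a small parameter. Near the critical point the motion that destroys droplets is very slow, and there is no reference configuration to expand around. Two ideas replace the expansion.

First idea. The automaton transports Ising measures exactly between certain surfaces in space--time, even in the presence of an interface. This is Baxter's $Z$--invariance \cite{Bax78}, in the form of the track exchanges used in \cite{GM,DKKMO}. The motion of an interface can therefore be read off from an equilibrium geodesic problem. If the resulting velocities amounted to a rigid translation, the Wulff shapes of three square lattices would have to match after linear changes of coordinates. The exact form of these shapes rules this out.

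Second idea. To iterate, we need the dynamics to forget a homogeneous initial condition faster than any power of time. Censoring and frozen boundary conditions do not preserve the stationary measure here, so we use entropy production, in the spirit of Holley \cite{Hol}. We prove a weak logarithmic Sobolev inequality for translation invariant measures that dominate the plus phase. After this step, the automaton observed on large cells is a weakly noisy eroder and Toom's combinatorics applies.

Section~\ref{s:model} introduces the model and states the results. Section~\ref{s:int} develops the theory of interfaces. Section~\ref{s:proof} proves the main results. The appendices adapt two known arguments, a Poincar\'e inequality and Toom's combinatorial lemma.

\section{Model and main results}\label{s:model}

\subsection{The automaton}

Fix $J_1,J_2,J_3>0$ and $h\in\R$. Given $\sigma\in\{-1,+1\}^{\Z^2}$, all spins are updated simultaneously and independently, and the spin at $x$ becomes $+1$ with probability
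\begin{equation}\label{rule}
\varphi^h_x(\sigma)=\tfrac12\Big[1+\tanh\big(J_1\sigma(x+e_1)+J_2\sigma(x+e_2)+J_3\sigma(x)+h\big)\Big].
\end{equation}
For $J_1=J_2=J_3\to\infty$ and $h=0$ this becomes Toom's majority rule. The case $h=0$ is called \emph{unperturbed}. We write $\varphi=\varphi^0$, and $P$ for its transition kernel.

\begin{definition}
An \emph{$\varepsilon$--perturbation of range $\varrho$} is a translation invariant PCA whose probabilities $\tilde\varphi_x(\sigma)$ depend only on the spins within distance $\varrho$ of $x$ and satisfy $|\tilde\varphi_x-\varphi_x|\le\varepsilon$.
\end{definition}

No symmetry or monotonicity is required. Small fields and small changes of the couplings are examples.

All processes are built from independent uniform variables $\omega(x,t)$, $(x,t)\in\Z^3$, by setting $\sigma_t(x)=+1$ if and only if $\omega(x,t)\le\tilde\varphi_x(\sigma_{t-1})$. We write $\sigma^\zeta_t$ for the perturbed process started from $\zeta$ at time $0$. We write $X^{\pm,s}_t$ for the unperturbed process started from the constant configuration $\pm$ at time $s$. The unperturbed dynamics preserves the order of configurations.

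The \emph{parents} of $z\in\Z^3$ are the points $z-f_i$, where $f_1=(-e_1,1)$, $f_2=(-e_2,1)$ and $f_3=(0,1)$. Its \emph{backward cone} consists of its iterated parents. We use the $\ell^\infty$ distance and put $\Lambda_n=[-n,n]^2\cap\Z^2$. Positive constants $c,C$ may change from line to line, and $O(t^{-\infty})$ means $O(t^{-k})$ for every $k$.

\subsection{Stationary measures at zero field}

The star--triangle relation \cite[Section 6.4]{Bax} provides $K_1,K_2,K_3>0$ such that
\begin{equation}\label{star}
\cosh(J_1s_1+J_2s_2+J_3s_3)=\mathrm{const}\cdot e^{K_1s_2s_3+K_2s_1s_3+K_3s_1s_2},\qquad s_i=\pm1.
\end{equation}
Regard $\Z^2$ as a triangular lattice, with couplings $K_1,K_2,K_3$ on the edges parallel to $e_2$, $e_1$ and $e_1-e_2$. Paths and boundaries in $\Z^2$ refer to this lattice. Let $\gamma_\Lambda(\cdot\,|\sigma)$ be the corresponding zero field Ising measure in $\Lambda$ with boundary condition $\sigma$, and let $\gamma^+_\Lambda$ be the one with plus boundary condition. Let $\mu^\pm$ be the maximal and minimal Gibbs states, and $m^*=\mu^+(\sigma(0))$.

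Two consecutive times, joined by edges from parents to children with couplings $J_i$, form a honeycomb lattice. Each triangular edge lies in exactly one triple of parents and in exactly one triple of children. By \eqref{star}, restriction to either time is thus an order preserving bijection from honeycomb Gibbs states to triangular ones. Hence $\mu^\pm P=\mu^\pm$. The time reversal of the stationary process uses
\[
\varphi^*_x(\sigma')=\tfrac12\big[1+\tanh\big(J_1\sigma'(x-e_1)+J_2\sigma'(x-e_2)+J_3\sigma'(x)\big)\big],
\]
so the dynamics is not reversible.

It is classical \cite[Sections 6.4 and 11.8]{Bax}, \cite{CDC} that $m^*>0$ if and only if
\begin{equation}\label{O}
\tanh J_1\tanh J_2+\tanh J_2\tanh J_3+\tanh J_3\tanh J_1>1 ,
\end{equation}
and that \eqref{O} is equivalent to $\sinh2J_i\sinh2K_i>1$, for any $i$. For $J_1=J_2=J_3=\beta$ it reads $\beta>\frac12\log(2+\sqrt3)$.

\subsection{Main results}

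The first theorem identifies the exact threshold of stability.

\begin{theorem}\label{t:stab}
\begin{enumerate}
\item Assume \eqref{O}. For every $\delta>0$ and $\varrho\ge1$ there is $\varepsilon>0$ such that every $\varepsilon$--perturbation of range $\varrho$ satisfies
\[
\E\,\sigma^+_t(x)\ge m^*-\delta,\qquad \E\,\sigma^-_t(x)\le-m^*+\delta\qquad\text{for all }x\in\Z^2,\ t\ge0.
\]
\item If \eqref{O} fails, the unperturbed automaton is ergodic.
\end{enumerate}
\end{theorem}

In particular, at every subcritical temperature the minus phase has infinite lifetime in a small positive field. The second theorem says that no droplet is supercritical, however large it is.

\begin{theorem}\label{t:drop}
Assume \eqref{O} and fix $\varrho\ge1$. There are $\varepsilon,c,C>0$ such that the following holds for every $\varepsilon$--perturbation of range $\varrho$.
\begin{enumerate}
\item If $\zeta$ equals $\pm$ outside $\Lambda_r$, $r\ge1$, then $\P[\sigma^\zeta_t\ne\sigma^\pm_t]\le Ce^{-ct}$ for all $t\ge Cr$.
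\item There are two distinct invariant measures $\nu^\pm$ such that, for every function $F$ depending on $k$ spins,
$|\E F(\sigma^\pm_t)-\nu^\pm(F)|\le Ck\|F\|_\infty e^{-ct}$.
\end{enumerate}
\end{theorem}

On a torus the escape does occur. Its time scale is set by the size of the system and not by the field.

\begin{theorem}\label{t:torus}
Assume \eqref{O}. Run the automaton \eqref{rule} on $(\Z/L\Z)^2$ from the minus configuration, and let $\tau_L=\inf\{t:\sum_x\sigma_t(x)\ge0\}$. There are $h_0,c,C>0$ such that
\[
\lim_{L\to\infty}\ \inf_{0\le h\le h_0}\P\big[e^{cL}\le\tau_L\le e^{CL}\big]=1 .
\]
\end{theorem}

\begin{remark}
The perturbed automata need not be solvable in any sense, but the unperturbed one must satisfy \eqref{star}. Thus we do not reach the critical point of Toom's rule with configuration independent noise. The proof gives no estimate of $h_0$ near the critical point.
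\end{remark}

\subsection{Further results on the unperturbed dynamics}

The theorems rest on two propositions. We denote by $\mathsf t$ the time coordinate on $\R^3$.

\begin{definition}\label{d:front}
A linear form $N$ on $\R^3$, not a multiple of $\mathsf t$, is a \emph{front} if the following holds. For all $\delta,R>0$ there is $c>0$ such that, for all large $T$, some random initial condition independent of $\omega$ yields an unperturbed process $Z$ with
\[
\pm\E Z_t(x)\ge m^*-e^{-cT}\qquad\text{whenever }0\le t\le T,\quad |x|\le RT,\quad \pm N(x,t)\ge\delta T .
\]
\end{definition}

By spin flip symmetry, nonzero multiples of fronts are fronts.

\begin{proposition}\label{p:fronts}
Under \eqref{O} there are fronts $N_1,N_2,N_3$ with $N_1+N_2+N_3=3\mathsf t$.
\end{proposition}

The three half--planes $\{N_i(\cdot,t)\le r\}$ then cut out a region that becomes empty at a time of order $r$.

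\begin{proposition}\label{p:relax}
Under \eqref{O}, $0\le\E X^{+,0}_t(0)-m^*=O(t^{-\infty})$.
\end{proposition}

\section{Interfaces in space--time}\label{s:int}

Throughout this section we assume \eqref{O}. We put $u=(1,-1,0)$, $f_\sH=(\frac12,\frac12,0)$ and $f_\sV=f_3$.

\subsection{Contours and dual correlations}

Consider a ferromagnetic Ising model with couplings $K_e$ on a finite simply connected piece of a planar graph. The dual edges that separate opposite spins split into connected components, called \emph{contours}. The boundary condition is either plus, or changes sign at exactly two faces $p$ and $q$. In the second case the contour through $p$ and $q$ is the \emph{interface}. Let $G$ be the two--point function of the dual Ising model, with free boundary condition and $\tanh K^*_e=e^{-2K_e}$. We use the following known facts.

\begin{itemize}
\item[(C1)] By Kramers--Wannier duality, $G(w,w')$ is the expectation, with plus boundary condition, of $\prod e^{-2K_e\sigma(x)\sigma(y)}$, over the edges $e=\{x,y\}$ crossed by a dual path from $w$ to $w'$. By Griffiths' inequalities, $G$ increases with the graph and $G(w,w')\ge G(w,v)G(v,w')$. So moving an argument to a neighbouring face changes $G$ by a bounded factor. By Simon's inequality \cite{Sim}, $G(w,w')\le\sum_{v\in B}G(w,v)G(v,w')$ if $B$ separates $w$ from $w'$.

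\item[(C2)] The contour edges have the law of the odd edges of a random current for the dual model. The switching lemma \cite{Aiz} gives
\[
\P[w\in\text{interface}]\le\frac{G(p,w)G(w,q)}{G(p,q)} .
\]
It also shows that $w$ and $w'$ lie on a common contour other than the interface with probability at most $G(w,w')^2$. (Condition on the interface, if there is one, and use the monotonicity of $G$.)

\item[(C3)] Let $\sH$ be the triangular lattice $\Z^2\times\{0\}$. Let $\sV$ be the square lattice generated by $u$ and $f_\sV$, with respective couplings $K_3$ and $J_3$. By \eqref{O} their duals are strictly subcritical. Each dual therefore has a unique Gibbs state, whose two--point function $G_\bullet$, $\bullet\in\{\sH,\sV\}$, decays exponentially \cite{ABF}. By supermultiplicativity the decay rate is a norm, and $G_\bullet(w,w')\le Ce^{-\|w-w'\|_\bullet}$. Conversely, in a convex region with diameter and inradius of order $\ell$, we have $G(w,w')\ge e^{-\|w-w'\|_\bullet-o(\ell)}$. To see this, push the segment slightly into the interior, cut it into steps of large fixed length, and use (C1).

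\item[(C4)] The norm $\|\cdot\|_\sV$ is the support function of the set of covectors $\xi$ with
\begin{equation}\label{onsager}
\sinh2K_3\,\cosh\xi(u)+\sinh2J_3\,\cosh\xi(f_\sV)\le\cosh2J_3\cosh2K_3 ;
\end{equation}
see \cite{CW,MW,ZA}.
\end{itemize}

A finite minus cluster is surrounded by a contour, so (C2) and (C3) give
\begin{equation}\label{path}
\mu^+[\text{a minus path joins }0\text{ to distance }r]\le Ce^{-cr}.
\end{equation}

We shall often \emph{explore} a finite set $D\subset\Z^2$ from a part $O$ of its outer boundary. This means revealing the sites of $D$ adjacent to $O$, the minus paths in $D$ that start at these sites, and the neighbours in $D$ of these paths. The remaining set $U\subset D$ is determined by the spins in $D\setminus U$. Its boundary spins are plus, except possibly those in $\partial D\setminus O$. For instance, exploring $\Lambda_\ell$ from its whole boundary under $\mu^+$ gives
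\begin{equation}\label{weak}
\gamma^+_{\Lambda_\ell}(\sigma(0))\le m^*+Ce^{-c\ell}.
\end{equation}

\subsection{Transport between surfaces}

The \emph{row} $(a,t)$ is the set $\{(x,t):x_1+x_2=a\}$. A \emph{surface} is a finite sequence of rows whose steps are of type $\sH$, from $(a,t)$ to $(a+1,t)$, or of type $\sV$, from $(a,t)$ to $(a,t+1)$. We turn it into a planar graph as follows. Each row carries its edges parallel to $u$, with coupling $K_3$. An $\sH$--step carries the triangular edges between its two rows. A $\sV$--step carries the edges parallel to $f_\sV$, with coupling $J_3$. Points of a surface have coordinates $b=a+t$ and $y=(x_1-x_2)/2$, and faces are identified with their barycentres.

We freeze the spins on the first and last rows. The graph is a strip of finite width, so it has a unique Gibbs measure. This measure is the limit of those obtained by also freezing the sites with $|y|>n$ to arbitrary values. The function $G$ of the surface is the corresponding limit, with plus boundary condition in (C1).

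\begin{lemma}\label{l:exchange}
Let $\Sigma$ contain the consecutive rows $(a,t)$, $(a+1,t)$, $(a+1,t+1)$, and let $\Sigma'$ be obtained by replacing $(a+1,t)$ with $(a,t+1)$. Sample the Gibbs measure on $\Sigma$ and generate the row $(a,t+1)$ by the unperturbed rule. Then the spins on $\Sigma'$ follow the Gibbs measure on $\Sigma'$ with the same frozen rows. In particular, the two Gibbs measures have the same marginal on the common rows.
\end{lemma}

\begin{proof}
The parent triangles of the sites of $(a,t+1)$ partition the edges inside $(a+1,t)$ together with those between $(a,t)$ and $(a+1,t)$. By \eqref{star}, the normalisations of the transition probabilities cancel the weights of these edges. The joint law is therefore Gibbs for the graph in which each of these triangles is replaced by a star.

In that graph each site of $(a+1,t)$ is adjacent to its three children and to nothing else. Summing over these spins and using \eqref{star} again produces the edges inside $(a,t+1)$ and those between $(a,t+1)$ and $(a+1,t+1)$. The result is the graph $\Sigma'$.
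\end{proof}

\begin{lemma}\label{l:seam}
If the faces $w,w'$ lie in a run of consecutive steps of type $\bullet$ of a surface, then $G(w,w')\le G_\bullet(w,w')$. Moreover $\|u\|_\sH=\|u\|_\sV=:\lambda_*$.
\end{lemma}

\begin{proof}
Add $n$ steps of type $\bullet$ at both ends of the surface, which increases $G$. By (C1), $G(w,w')$ is the expectation of a function of the rows of the run. By Lemma~\ref{l:exchange} it is unchanged when we permute the steps before the run, or the steps after it. We may thus move the new steps next to the run. As $n\to\infty$, uniqueness of the dual Gibbs state gives convergence to $G_\bullet(w,w')$.

Next consider the surface with steps $\sH^n\sV^n\,\sH\sV\,\sH^n\sV^n$. By the same argument, $G(w,w+ku)$ tends to $G_\sH(w,w+ku)$ if $w$ is in the central $\sH$--step, and to $G_\sV(w,w+ku)$ if $w$ is in the central $\sV$--step. By (C1) the two quantities differ by a factor that is bounded in $n$ and $k$. Hence their decay rates in $k$ agree.
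\end{proof}

\subsection{Construction of fronts}

For $|\lambda|<\lambda_*$ define the concave functions
\[
g_\bullet(\lambda)=\min_{y\in\R}\big[\|f_\bullet+yu\|_\bullet-\lambda y\big].
\]
Where $g_\bullet$ is differentiable, the minimiser is $y_\bullet(\lambda)=-g'_\bullet(\lambda)$. By convex duality, $g_\bullet(\lambda)$ is the largest value of $\xi(f_\bullet)$ over the covectors $\xi$ in the dual unit ball with $\xi(u)=\lambda$. In particular $(\lambda,g_\sV(\lambda))$ gives equality in \eqref{onsager}, and $g_\sV$ is analytic and strictly concave.

\begin{lemma}\label{l:front}
Suppose that $g_\sH$ is differentiable at $\lambda\in(-\lambda_*,\lambda_*)$. The linear form $N$ with $N(u)=1$, $N(f_\sH)=-y_\sH(\lambda)$ and $N(f_\sV)=-y_\sV(\lambda)$ is a front.
\end{lemma}

\begin{proof}
Fix $\delta,R>0$ and let $A=\lceil(2R+2)T\rceil$. For $0\le t\le T$, let $\Sigma_t$ join the row $(-A,0)$ to the row $(A,T)$ by the steps $\sV^t\,\sH^{2A}\,\sV^{T-t}$. Freeze the two end rows to the sign of $N$, and let $\pi_t$ be the Gibbs measure on $\Sigma_t$.

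Sample $\pi_0$, and let $Z_0$ be its restriction to time $0$, extended arbitrarily to $\Z^2$. Repeated use of Lemma~\ref{l:exchange} leads from $\Sigma_0$ to $\Sigma_t$ by generating the rows $(a,s)$ with $-A\le a<A$ and $1\le s\le t$. If $|x|\le RT$, these rows contain the part of the backward cone of $(x,t)$ at positive times. So $Z_t(x)$ has the law of the spin at $(x,t)$ under $\pi_t$, and it remains to prove an equilibrium estimate. We do so with the sites $|y|>n$ frozen to the sign of $y$, uniformly in large $n$.

\emph{The interface stays near $\{N=0\}$.} On $\Sigma_t$ we have $N=y-\psi(b)$, where $\psi$ is piecewise linear with slope $y_\bullet(\lambda)$ on steps of type $\bullet$. Write $g(\lambda',b)=g_\bullet(\lambda')$ if $b$ lies in a step of type $\bullet$. Put
\[
d=\lambda\big(y(q)-y(p)\big)+\int_{b(p)}^{b(q)}g(\lambda,b)\,db .
\]
Up to $O(1)$, this is the length of the graph of $\psi$ measured with the two norms. Apply (C1) and the lower bound of (C3) along this graph. Runs with fewer than $\delta'T$ steps can be crossed at a cost $e^{-C\delta'T}$, and $\delta'$ is arbitrary. We get, uniformly in $t$,
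\begin{equation}\label{low}
G(p,q)\ge e^{-d-o(T)}.
\end{equation}

For upper bounds, use Simon's inequality at the (at most two) changes of type, and Lemma~\ref{l:seam} within each run. This gives $G(w,w')\le Ce^{-c|w-w'|}$. It also gives, for fixed $|\lambda'|<\lambda_*$ and $b(w)\le b(w')$,
\begin{equation}\label{up}
G(w,w')\le CT^2\exp\Big(-\lambda'\big(y(w')-y(w)\big)-\int_{b(w)}^{b(w')}g(\lambda',b)\,db\Big).
\end{equation}
Indeed, for $0\le b\le CT$ the quantity $\|bf_\bullet+yu\|_\bullet-\lambda'y-bg_\bullet(\lambda')$ is nonnegative and at least $c|y|-CT$. Each sum over an intermediate face therefore costs only a factor $CT$.

Apply \eqref{up} to $(p,w)$ with $\lambda'=\lambda+\eta$, and to $(w,q)$ with $\lambda'=\lambda$. Since $g_\bullet(\lambda+\eta)-g_\bullet(\lambda)=-\eta y_\bullet(\lambda)+o(\eta)$, we obtain
\[
G(p,w)G(w,q)\le CT^4\exp\big(-d-\eta N(w)+o(\eta)T\big).
\]
Take $|\eta|$ small and fixed, with the sign of $N(w)$, and sum over the faces with $|N(w)|\ge\delta T/2$. By (C2) and \eqref{low}, the interface lies in $\{|N|<\delta T/2\}$ except with probability $e^{-cT}$.

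\emph{Spins away from the interface.} Let $z=(x,t)$ with $|x|\le RT$ and $N(z)\ge\delta T$. For small $\delta'>0$, the box $B$ of radius $\delta'T$ around $z$ at time $t$ lies in the $\sH$--run and in $\{N>\delta T/2\}$. Suppose that the interface lies in $\{|N|<\delta T/2\}$, and that a minus path joins $z$ or one of its neighbours to the inner boundary of $B$. The interface separates this path from the minus boundary. Hence its minus cluster is surrounded by a circuit of contour edges with diameter at least $cT$.

This circuit is not part of the interface, because the ray from $z$ in direction $u$ does not meet the interface. Sum the bound $G(w,w')^2\le Ce^{-c|w-w'|}$ over the faces $w$ along this ray and the faces $w'$ with $|w-w'|\ge c\max(T,|w-z|)$. By (C2), such a circuit exists with probability at most $e^{-cT}$.

If there is no such minus path, the exploration of $B$ from its boundary leaves a set $U\ni z$ with plus boundary, and $\gamma^+_U(\sigma(z))\ge m^*$. Thus $\pi_t(\sigma(z))\ge m^*-e^{-cT}$. The case $N(z)\le-\delta T$ is symmetric.
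\end{proof}

\subsection{Fronts are not a rigid translation}

\begin{lemma}\label{l:rigid}
Let $(u,v)$ and $(u',v')$ be bases of $\R^2$, let $A,B,A',B'>0$ and let $c_0,c_0'\in\R$. If the curves
\[
A\cosh\xi(u)+B\cosh(\xi(v)+c_0)=1,\qquad A'\cosh\xi(u')+B'\cosh(\xi(v')+c_0')=1
\]
in the dual plane share an arc, then $u'\in\{\pm u,\pm v\}$.
\end{lemma}

\begin{proof}
Let $X,Y$ and $X',Y'$ be the arguments of the hyperbolic cosines, and write $u'=\alpha u+\beta v$. On a subarc, $Y$ is an analytic function of $X$. Continue it through the complex plane, avoiding its discrete set of branch points, to large real $X$. Both equations continue to hold. The first gives, for some sign $\kappa$,
\begin{equation}\label{tent}
\kappa Y-X=\mathrm{const}-(2/A)\,e^{-X}+O(e^{-2X}),\qquad X\to+\infty .
\end{equation}
Both signs occur, since a turn around a real branch point with $Y=0$ changes $Y$ into $-Y$.

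Along this branch, $X'$ and $Y'$ are real multiples of $X$ up to bounded terms, and the multiples are not both zero. By the second equation they have the same modulus, which is $r=|\alpha+\kappa\beta|$. Change the signs of $X'$ and $Y'$ so that their real parts tend to $+\infty$. The expansion \eqref{tent} for the second equation shows that $Y'-X'$ converges, at a distance of exact order $e^{-rX}$ from its limit.

On the other hand, $Y'-X'$ is a nonconstant affine function of $(X,Y)$ that is bounded along the branch. So it is a nonconstant affine function of $\kappa Y-X$, and \eqref{tent} forces $r=1$. Hence $|\alpha+\beta|=|\alpha-\beta|=1$, which is the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:fronts}]
It suffices to show that $\mathsf t$ lies in the linear span of the fronts. Indeed, $3\mathsf t$ is then a sum of at most three fronts, and a term can be split if there are fewer. Suppose that it does not. Then some $w\in\R^3$ with $\mathsf t(w)=1$ is annihilated by every front.

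Write $w=f_\sV+\alpha f_\sH+\beta u$. By Lemma~\ref{l:front}, $g'_\sV+\alpha g'_\sH+\beta=0$ almost everywhere on $(-\lambda_*,\lambda_*)$. Hence
\[
g_\sV(\lambda)+\alpha g_\sH(\lambda)+\beta\lambda=c_0 ,
\]
and $\alpha\neq0$ because $g_\sV$ is strictly concave.

Let $\cW$ be the dual unit ball of $\|\cdot\|_\sH$. The covectors with $\xi(u)=\lambda$ and $\xi(f_\sH)=g_\sH(\lambda)$ form an arc $\cA$ of $\partial\cW$ that contains no segment. The vector $v=f_\sV-w=-\alpha f_\sH-\beta u$ is independent of $u$, and on $\cA$ we have $\xi(v)+c_0=g_\sV(\lambda)$. By (C4), $\cA$ lies on a curve of the form in Lemma~\ref{l:rigid}. So does $-\cA$, with $-c_0$ in place of $c_0$. Together these arcs cover $\partial\cW$, except for the two faces (points or segments) on which $|\xi(u)|=\|u\|_\sH$.

A linear map that permutes $f_1,f_2,f_3$ preserves $\Z^3$ and $\mathsf t$, and it only permutes the couplings. The preceding argument therefore applies to each of the three directions $u_i=f_j-f_k$, $\{i,j,k\}=\{1,2,3\}$, with the same $w$ and $\cW$. It yields vectors $v_i$ and arcs $\cA_i$. Since $\cA_3$ contains no segment, it shares a subarc with $\cA_1$ or $-\cA_1$, and another with $\cA_2$ or $-\cA_2$. By Lemma~\ref{l:rigid}, both $u_1$ and $u_2$ belong to $\{\pm u_3,\pm v_3\}$. This is impossible, because $u_1,u_2,u_3$ are pairwise not parallel.
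\end{proof}

\section{Proof of main results}\label{s:proof}

\subsection{Entropy production}

For a translation invariant measure $\nu$, let
\[
s(\nu)=\lim_{n\to\infty}|\Lambda_n|^{-1}\KL\big(\nu|_{\Lambda_n}\,\big\|\,\gamma^+_{\Lambda_n}\big)\in[0,C].
\]
This is the energy density minus the entropy density, plus a constant. Let $\cP=\{x:x_2<0,\text{ or }x_2=0\text{ and }x_1<0\}$ be the lexicographic past of the origin, and let $D_\ell=\Lambda_\ell\setminus\cP$.

Let $\cG$ be generated by the spins outside the translates $D_\ell+v$ with $v\in4\ell\Z^2\setminus\cP$. It contains the spins of $\cP$ and of $\partial D_\ell$. For $x\in D_\ell$ put
\[
a_x=\nu\big[\sigma(x)=+1\mid\cG,\ \sigma|_{D_\ell\setminus\{x\}}\big],\qquad \gamma_x=\gamma_{\{x\}}\big(\sigma(x)=+1\mid\sigma\big).
\]

\begin{lemma}\label{l:prod}
For all couplings, all translation invariant $\nu$ and all $x\in D_\ell$,
\[
\nu\big[(a_x-\gamma_x)^2\big]\le C\ell^2\big(s(\nu)-s(\nu P)\big).
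\]
\end{lemma}

\begin{proof}
Let $\sigma$ have law $\nu$, and let $\sigma'$ be the next configuration. The entropy densities satisfy $\mathsf h(\sigma)+\mathsf h(\sigma'|\sigma)=\mathsf h(\sigma')+\mathsf h(\sigma|\sigma')$. By \eqref{star}, the mean logarithm per site of either kernel $\varphi$, $\varphi^*$ is, up to the same constant, the triangular energy of the conditioning layer minus the honeycomb energy. Combining these two facts gives
\[
s(\nu)-s(\nu P)=\lim_{n\to\infty}|\Lambda_n|^{-1}\,\E\KL\Big(\mathrm{law}\big(\sigma|_{\Lambda_n}\mid\sigma'\big)\,\Big\|\,\bigotimes_{y\in\Lambda_n}\varphi^*_y(\sigma')\Big),
\]
where $\varphi^*_y$ is viewed as a law on $\{\pm1\}$.

Apply the chain rule, revealing first the sites outside all the translates $D_\ell+v$, $v\in4\ell\Z^2$, and then the translates in lexicographic order. Within each translate, reveal the copy of $x$ last. All terms are nonnegative. Martingale convergence and Pinsker's inequality give
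\[
\E\big[(a'-\varphi^*_x(\sigma'))^2\big]\le16\ell^2\big(s(\nu)-s(\nu P)\big),\qquad a'=\P\big[\sigma(x)=+1\mid\cG,\sigma|_{D_\ell\setminus\{x\}},\sigma'\big].
\]

Define $a''$ like $a'$, but without conditioning on the three children of $x$. All other parents of these children are known. By Bayes' formula, the odds of $a'$ are those of $a''$ times an explicit likelihood ratio, bounded away from $0$ and $\infty$. By \eqref{star}, the odds of $\varphi_x^*(\sigma')$ are those of $\gamma_x$ times the same ratio. Hence $|a''-\gamma_x|\le C|a'-\varphi^*_x(\sigma')|$. Since $a_x$ is a conditional expectation of $a''$, Jensen's inequality concludes the proof.
\end{proof}

\begin{lemma}\label{l:lsi}
Assume \eqref{O}. Uniformly over translation invariant $\nu$ that stochastically dominate $\mu^+$,
\[
s(\nu)\le e^{o(\ell)}\big(s(\nu)-s(\nu P)\big)+Ce^{-c\ell}.
\]
\end{lemma}

\begin{proof}
Let $q_r(\sigma)$ be the probability of a plus at the origin for the Ising measure in $D_r$, with boundary condition $\sigma$ on $\cP$ and plus elsewhere. It decreases in $r$ to a limit $q_\infty$. We first claim that
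\begin{equation}\label{qq}
\nu(q_r-q_\infty)\le Ce^{-cr}.
\end{equation}
Take $r'>r$, draw $\sigma$ from $\nu$, and sample the measure that defines $q_{r'}$. The resulting configuration dominates $\mu^+$, because resampling is monotone and preserves $\mu^+$. Explore $D_r$ from $\partial D_r\setminus\cP$. By \eqref{path}, the origin remains unexplored except with probability $Ce^{-cr}$. In that case its conditional probability of being plus is at least $q_r$. This proves \eqref{qq}.

Let $r=\lfloor\ell/2\rfloor$, and let $\cH$ be any $\sigma$--field containing the spins of $\cP$. Apply the chain rule to $\KL(\nu|_{\Lambda_n}\|\gamma^+_{\Lambda_n})$ in lexicographic order. At a site far from the boundary, the conditional probability under $\gamma^+_{\Lambda_n}$ lies between the translates of $q_\infty$ and $q_r$, by monotonicity. It is bounded away from $0$ and $1$, so the divergence at that site is at most a constant times the squared difference of the two conditional probabilities. By \eqref{qq} and Jensen's inequality,
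\begin{equation}\label{chain}
s(\nu)\le C\,\nu\Big[\big(\nu[\sigma(0)=+1\mid\cH]-q_r\big)^2\Big]+Ce^{-c\ell}.
\end{equation}

Now explore $D_\ell$ from $\partial D_\ell\setminus\cP$ under $\nu$, and let $U$ be the remaining set. Let $\cH$ be generated by $\cG$, $U$ and the spins in $D_\ell\setminus U$. By \eqref{path}, $U\supset D_r$ except with probability $Ce^{-c\ell}$. On that event $\gamma_U(\sigma(0)=+1|\sigma)$ lies in $[q_\infty,q_r]$.

The boundary of $U$ is plus outside $\cP$, so the Poincar\'e inequality of Lemma~\ref{l:poinc} holds for $\gamma_U=\gamma_U(\cdot\,|\sigma)$. Apply it to $F=\sqrt{d\nu[\,\cdot\,|\cH]/d\gamma_U}$. The squared total variation distance between the two measures is at most $1-\gamma_U(F)^2=\Var_{\gamma_U}F$. Moreover, for $x\in U$,
\[
\gamma_U(\Var_xF)=\nu\Big[1-\Big(\sqrt{a_x\gamma_x}+\sqrt{(1-a_x)(1-\gamma_x)}\Big)^2\Bigm|\cH\Big]\le C\nu\big[(a_x-\gamma_x)^2\mid\cH\big].
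\]
Together with \eqref{qq}, this bounds the right hand side of \eqref{chain} by
\[
e^{o(\ell)}\sum_{x\in D_\ell}\nu\big[(a_x-\gamma_x)^2\big]+Ce^{-c\ell}.
\]
The statement follows from Lemma~\ref{l:prod}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:relax}]
The law $\nu_j$ of $X^{+,0}_j$ is translation invariant and dominates $\mu^+$. Fix $k$ and take $\ell=\lfloor k\log t\rfloor$. For large $t$ and all $j$, Lemma~\ref{l:lsi} gives
\[
s(\nu_{j+1})\le(1-t^{-1/2})s(\nu_j)+Ct^{-1/2}\,t^{-ck}.
\]
Hence $s(\nu_t)\le Ce^{-\sqrt t}+Ct^{-ck}$, that is, $s(\nu_t)=O(t^{-\infty})$.

Apply the chain rule once more, revealing last the translates of $\Lambda_t$ by $4t\Z^2$. The inequalities of Pinsker and Jensen give
\[
\nu_t(\sigma(0))\le\nu_t\big[\gamma_{\Lambda_t}(\sigma(0)\,|\,\cdot\,)\big]+Ct\sqrt{s(\nu_t)}\le\gamma^+_{\Lambda_t}(\sigma(0))+O(t^{-\infty}).
\]
We conclude by \eqref{weak}.
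\end{proof}

\subsection{Reduction to an eroder}

In this subsection we assume \eqref{O}. Two ordered spins differ with probability equal to half the difference of their means. This turns the estimates obtained so far into exact agreement between trajectories.

\begin{lemma}\label{l:half}
Let $N$ be a front, $\delta>0$ and $z=(x,T)$. Let $Y$ be the unperturbed process started at time $0$ from the configuration equal to $X^{+,-T}_0$ on $H=\{y:N(y,0)\ge N(z)-\delta T\}$ and to $-1$ elsewhere. Then
\[
\P\big[Y_T(x)\ne X^{+,0}_T(x)\big]=O(T^{-\infty}).
\]
\end{lemma}

\begin{proof}
By translation invariance we may assume $|x|\le CT$ and $\delta T/4\le N(z)\le\delta T/2$. Let $Z$ be given by Definition~\ref{d:front}, with $\delta/4$ in place of $\delta$ and $R$ large. Let $s=\lfloor\delta'T\rfloor$, with $\delta'\in(0,1)$ so small that $N$ varies by at most $\delta T/4$ on a backward cone of height $s$. Consider a point $(y,s)$ in the backward cone of $z$. All equalities below that compare ordered spins hold except with probability $O(T^{-\infty})$, by Proposition~\ref{p:relax}, its mirror image, and Definition~\ref{d:front}.

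If $N(y,s)\ge-\delta T/4$, the cone of $(y,s)$ meets time $0$ inside $H$. Therefore
\[
Y_s(y)=X_s^{+,-T}(y)=X^{+,0}_s(y)\ge Z_s(y).
\]
If $N(y,s)<-\delta T/4$, then $Z_s(y)=X^{-,0}_s(y)\le Y_s(y)$.

A union bound over $y$ and monotonicity give $Z_T(x)\le Y_T(x)\le X^{+,0}_T(x)$. The two outer spins are equal because $N(z)\ge\delta T/4$.
\end{proof}

Take $N_1,N_2,N_3$ from Proposition~\ref{p:fronts}. Fix an integer $M$ such that each $N_i$ varies by at most $T/8$ on a spatial square of side $T/M$, and let $T$ be a multiple of $M$. The \emph{cell} $v=(k,n)\in\Z^2\times\Z$, of \emph{level} $n$, is the set of sites of $(T/M)(k+[0,1)^2)$ at time $nT$. We put $N_i(v)=N_i(kT/M,nT)$, and we let $X_v$ be the restriction of $X^{+,(n-1)T}_{nT}$ to $v$. Two cells are \emph{adjacent} if their levels differ by at most $1$ and $|k-k'|\le2(\varrho+1)(M+1)$. The degree of this graph does not depend on $T$.

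A point $(x,t)$ is \emph{exceptional} if $\omega(x,t)$ is within $\varepsilon$ of one of the values of $\varphi$. This has probability at most $16\varepsilon$. At all other points, every $\varepsilon$--perturbation acts as the unperturbed rule. The cell $v=(k,n)$ is \emph{faulty} if one of the following occurs.
\begin{enumerate}
\item[(a)] The cell or its backward cone contains an exceptional point with time in $((n-1)T,nT]$.
\item[(b)] For some $i$, the following unperturbed process differs from $X_v$ on $v$. It starts at time $(n-1)T$, and it is then equal to $X^{+,(n-2)T}_{(n-1)T}$ on $\{N_i\ge N_i(v)-3T/8\}$ and to $-1$ elsewhere.
\end{enumerate}
By Lemma~\ref{l:half} with $\delta=1/4$, the probability of being faulty tends to $0$ when $\varepsilon\to0$ and then $T\to\infty$. These events have a range of dependence, in cells, that does not depend on $T$. So for any $\eta>0$ we can fix $T$, and then $\varepsilon$, such that any $j$ given cells are all faulty with probability at most $\eta^j$.

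Call a finite connected set $\Gamma$ of cells \emph{$\theta$--dense} if at least $\theta|\Gamma|$ of its cells are faulty. This has probability at most $(2\eta^\theta)^{|\Gamma|}$. At most $C^j$ connected sets of size $j$ contain a given cell. Hence, for small $\eta$,
\begin{equation}\label{peierls}
\P[\,v\text{ lies in a }\theta\text{--dense set of at least }m\text{ cells}\,]\le(C\eta^\theta)^m,
\end{equation}
with $C$ independent of $\eta$ and $T$.

Consider a perturbed trajectory started at a time $s$ from a configuration that is plus outside $\Lambda_r$. Let $n_0=\lceil s/T\rceil$. A cell $v$ of level at least $n_0$ is \emph{bad} if it is faulty, or if the trajectory does not dominate $X_v$ on $v$. We make three observations.

\begin{itemize}
\item[(B1)] At level $n_0$, a bad cell that is not faulty lies in the \emph{island} $\{|k|\le r'\}$, where $r'=r+M+1$. If the initial configuration is all plus, there is no such cell and we take the island to be empty.

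\item[(B2)] Let $v$ be bad and not faulty, of level $n>n_0$. For each $i$ there is a bad cell $v'$ of level $n-1$, with $|k-k'|\le M+1$, such that $N_i(v')\ge N_i(v)-T/2$. Indeed, otherwise the trajectory would dominate the initial condition in (b) on the base of the cone of $v$, and so it would dominate $X_v$. The linear forms $L_i(v)=2(N_i(v)/T-n)$ do not depend on $T$, and they satisfy
\[
L_1+L_2+L_3=0,\qquad L_i(v')\ge L_i(v)+1 .
\]

\item[(B3)] On a cell of level $n>n_0$ that is not bad, the trajectory equals $X_v$. The missing inequality follows from monotonicity, since (a) fails.
\end{itemize}

Properties (B1) and (B2) are the input of Toom's combinatorics. The following deterministic consequence is proved in Appendix~\ref{a:toom}.

\begin{lemma}\label{l:toom}
There are $\theta,C_1>0$, independent of $T$, with the following property. Let $v$ be a bad cell of level $n$, and suppose that the island is empty or that $n-n_0\ge C_1r'$. Then $v$ lies in a $\theta$--dense set whose cells have levels in $[n_0,n]$.
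\end{lemma}

\subsection{Proofs of the theorems}

The class of perturbations is invariant under spin flip, so it is enough to treat the plus phase. We translate time so that the observation time is a multiple of $T$.

\begin{proof}[Proof of Theorem~\ref{t:stab}]
Item 1. The island is empty. By Lemma~\ref{l:toom} and \eqref{peierls}, the cell $v$ containing $(x,t)$ is bad with probability at most $C\eta^\theta$. The spins of $X_v$ have mean at least $m^*$. Hence $\E\,\sigma_t^+(x)\ge m^*-2C\eta^\theta$, and $\eta$ is arbitrary.

Item 2. This is the argument of \cite{Kun,DLR}. The monotone limits of the laws of $X^{\pm,0}_t$ are translation invariant and stationary. For either limit, Lemma~\ref{l:prod} gives $a_x=\gamma_x$. Take $x=(0,\lfloor\ell/2\rfloor)$, translate it to the origin, and let $\ell\to\infty$. This yields the single site DLR equations, so both limits are Gibbs states. If \eqref{O} fails they coincide, and ergodicity follows by monotonicity.
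\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:drop}]
We observe at time $0$ two perturbed trajectories. For item 1 they start at time $-t$ from $\zeta$ and from the plus configuration. For item 2 they start from the plus configuration at times $-t$ and $-t'\le-t$.

Suppose that they differ on a cell $v$ of level $0$. A discrepancy on a cell requires a discrepancy on an adjacent cell of the previous level. So there is a path of $m=\lfloor t/(2T)\rfloor$ cells, starting at $v$ and going down one level at each step, on each of which the trajectories differ. By (B3), each of these cells is bad for one of the two trajectories. If $t\ge Cr$ (with $r=1$ for item 2), Lemma~\ref{l:toom} places each such cell in a $\theta$--dense set $\Gamma$. This set is contained in the graph ball of radius $|\Gamma|$ around the cell.

By the Vitali covering lemma, we can select disjoint balls whose triples cover the path. Let $S$ be the total size of the corresponding sets $\Gamma$. A tripled ball meets at most $7|\Gamma|$ levels, so $m\le7S$. The union of the path and the selected sets is connected, has between $m$ and $8S$ cells, and contains at least $\theta S$ faulty ones. It is therefore $\theta/8$--dense. By \eqref{peierls}, with $\eta$ small, the trajectories differ on $v$ with probability at most $Ce^{-ct}$.

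Item 1 follows by summing over the $O((r+t)^2)$ cells on which a discrepancy is possible. For item 2, the bound shows that the laws of $\sigma_t^+$ converge at the stated rate. The limit $\nu^+$ is invariant by the Feller property, and $\nu^+\neq\nu^-$ by Theorem~\ref{t:stab}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:torus}]
\emph{Lower bound.} We show that, for every $\varepsilon$--perturbation of range $1$ with $\varepsilon$ small, started from plus,
\begin{equation}\label{tor}
\P\Big[\sum\nolimits_x\sigma^+_t(x)\le0\Big]\le C(t+1)L^2e^{-cL}.
\end{equation}
A union bound over $t$ and a spin flip then give the claim.

Lift the process to $\Z^2$ with periodic $\omega$. Lemma~\ref{l:toom} still applies. Let $m=\lfloor c_0L\rfloor$, with $c_0$ so small that the cells in any graph ball of radius $10m$ involve no repeated variable. Within such a ball the previous probability bounds hold.

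Suppose that a $\theta$--dense set $\Gamma$ has at least $m$ cells. Visit it by a walk of length at most $2|\Gamma|$, and cut the walk into at most $3|\Gamma|/m$ pieces of at most $m$ cells. One piece contains at least $\theta m/3$ faulty cells. By periodicity and \eqref{peierls}, the probability that this happens between times $0$ and $t$ is at most $C(t+1)L^2e^{-cm}$.

Otherwise, each bad cell at time $t$ lies in a $\theta$--dense set of fewer than $m$ cells. Let $\delta=m^*/32$, and let $Q$ be a square of $m\times m$ cells at time $t$. If $Q$ contains $\delta m^2$ bad cells, Vitali's lemma gives disjoint $\theta$--dense sets $\Gamma_j$ that meet $Q$, with $|\Gamma_j|<m$ and $\sum_j|\Gamma_j|^2\ge\delta m^2/C$. To bound the probability of this event, apply Markov's inequality to the maximum of $\prod_je^{|\Gamma_j|^2/m}$ over such disjoint families, and expand the product. This gives the bound
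\[
e^{-\delta m/C}\exp\sum_\Gamma\big(e^{|\Gamma|^2/m}-1\big)(2\eta^\theta)^{|\Gamma|}\le\exp\Big(-\frac{\delta m}C+m\sum_{j\ge1}j^2(C\eta^\theta)^j\Big)\le e^{-cm}
\]
for small $\eta$. The first sum runs over the connected sets of fewer than $m$ cells that meet $Q$.

A bounded number of such squares, of total area at most $4L^2$, cover a period. So the bad cells cover at most a fraction $m^*/8$ of the torus, except with probability $C(t+1)L^2e^{-cL}$. The field $X^{+,t-T}_t$ is finitely dependent and has mean at least $m^*$. Its average is therefore at least $m^*/2$, except with probability $e^{-cL^2}$. Outside these events the average of $\sigma^+_t$ is at least $m^*/4$, which proves \eqref{tor}.

\emph{Upper bound.} By monotonicity in $h$, it is enough to take $h=0$. The triangular Ising measure $\mu_L$ on the torus is stationary, and two consecutive configurations $(\sigma,\sigma')$ follow the honeycomb Ising measure. The honeycomb torus has cutwidth $O(L)$, so its Poincar\'e constant is at most $e^{CL}$ \cite{BKMP}. For a function $F$ of $\sigma'$, this gives
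\[
\Var F\le e^{CL}L^2\,\E\Var(F\mid\sigma)=e^{CL}L^2\big(\Var F-\Var PF\big).
\]
Since $\min\mu_L\ge e^{-CL^2}$, the mixing time is at most $e^{CL}$. By symmetry, $\mu_L[\sum_x\sigma(x)\ge0]\ge1/2$. The Markov property then gives $\P[\tau_L>Le^{CL}]\le(3/4)^L$.
\end{proof}

\appendix
\section{A Poincar\'e inequality}

The following lemma adapts the sweeping argument of Martinelli \cite{Mar}. We write $\Var_A$ for the conditional variance given the spins outside $A$.

\begin{lemma}\label{l:poinc}
Assume \eqref{O}. Let $U\subset Q=[-\ell,\ell]\times[0,\ell]$. Let $\gamma$ be the Ising measure in $U$ with a boundary condition that is plus at all boundary sites with $x_2\ge1$. Then, uniformly in $U$, in the boundary condition and in $F$,
\[
\Var_\gamma F\le e^{o(\ell)}\sum_{x\in U}\gamma(\Var_xF).
\]
\end{lemma}

\begin{proof}
Fix $\delta>0$ and let $k=\lceil\delta\ell\rceil$. Let $E$ be the event that no minus path joins the heights $\lfloor k/2\rfloor$ and $k-2$ within the horizontal strip between them. Consider the measure in $Q$ with minus boundary condition at height $-1$ and plus elsewhere. We claim that it gives $E$ a probability $\rho\ge e^{-o(\ell)}$.

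Its density with respect to $\gamma_Q^+$ is $\Phi/\gamma_Q^+(\Phi)$, where $\Phi$ is the decreasing function in (C1) for the dual path along the bottom. By (C3), $\gamma^+_Q(\Phi)\le Ce^{-2\ell\|e_1\|_\sH}$. Condition on the spins at heights at least $\lfloor k/2\rfloor$, which determine $E$. The conditional mean of $\Phi$ is smallest when they are all plus, and by (C3) it is then at least $e^{-2\ell\|e_1\|_\sH-o(\ell)}$. Since $\gamma_Q^+(E)\ge1/2$ by \eqref{path}, the claim follows.

Put $A_j=U\cap\{x_2\ge jk\}$ and $B_j=A_j\setminus A_{j+2}$. The boundary of $A_{j+1}$ is plus, except at its bottom. Couple the measures in $A_{j+1}$ for two bottom conditions above the one with minus bottom, and explore the latter from the bottom. By the claim and monotonicity, the two samples agree on $A_{j+2}$ with probability at least $\rho$. So resampling $A_{j+1}$ and then $B_j$ contracts total variation in $A_j$ by a factor $1-\rho$.

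On functions with zero conditional mean given the outside of $A_j$, the product of the two conditional expectations therefore has spectral radius at most $1-\rho$. Being a product of orthogonal projections, it has norm at most $\sqrt{1-\rho}$. This yields
\[
\gamma(\Var_{A_j}F)\le\frac2\rho\big[\gamma(\Var_{A_{j+1}}F)+\gamma(\Var_{B_j}F)\big].
\]
Each $B_j$ has cutwidth $O(k)$, so its Poincar\'e constant is at most $\ell^Ce^{Ck}$ for every boundary condition \cite{Mar,BKMP}. After at most $1/\delta+1$ iterations we obtain the constant $e^{C\delta\ell+o(\ell)}$, and $\delta$ is arbitrary.
\end{proof}

\section{Toom's combinatorial lemma}\label{a:toom}

We prove Lemma~\ref{l:toom} by the spanning argument of \cite{Toom,BS,Gacs}, treating the whole island as a single source.

Call a bad cell \emph{terminal} if it is faulty or lies in the island. From each other bad cell $w$, draw arrows to three bad cells $\mathsf e_i(w)$ given by (B2). Keep only the cells that can be reached from $v$ by arrows, and link together those in the island.

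A \emph{cluster} of level $j$ is a class of cells of level $j$ that are connected by arrows and links within levels at most $j$. A cluster is a single faulty cell, or the island cluster, or consists of cells that are not terminal. In the first two cases we call it terminal. In the last case, its \emph{children} are the clusters that contain the heads of its arrows. Distinct clusters have no common child. The children of a cluster are connected to one another by \emph{forks}, that is, pairs $\{\mathsf e_i(w),\mathsf e_{i'}(w)\}$ with $w$ in the cluster. The two cells of a fork are adjacent.

The \emph{span} of a triple $(w_1,w_2,w_3)$ is $\sum_iL_i(w_i)$. Since $\sum_iL_i=0$, there is $C_1\ge1$ such that the span is at most $C_1$ for triples in a fork, and at most $C_1r'$ for triples in the island.

We claim that for each cluster of level $j$, and each triple $(w_i)$ in it, there is a set $\Gamma$ with the following properties. It contains the $w_i$. It is connected once the island cells are linked, and it contains at most three island cells. It meets exactly $k\ge1$ terminal clusters, all descending from the given cluster or equal to it. Finally, for some integer $m\ge0$,
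\begin{equation}\label{span}
|\Gamma|\le3(m+k),\qquad \sum_iL_i(w_i)+3m\le C_1(k-1)+C_1r'\chi,\qquad m\ge(j-n_0)\chi ,
\end{equation}
where $\chi=1$ if $\Gamma$ meets the island and $\chi=0$ otherwise.

For a terminal cluster take $\Gamma=\{w_1,w_2,w_3\}$, $m=0$ and $k=1$. Otherwise let $w_i'=\mathsf e_i(w_i)$. Choose a minimal tree of children and forks that connects the children containing $w_1',w_2',w_3'$. If it has $g$ children, then it has $g-1$ forks. Give each child and each fork of the tree a triple. Its $i$--th entry is $w'_i$ for the child that contains $w_i'$. In all other cases, it is the cell through which the tree leaves this node in the direction of that child.

Consider an incidence between a fork and a child, at a cell $w$. For each $i$, this incidence supplies $w$ as the $i$--th entry of exactly one of the two nodes. So it contributes $\sum_iL_i(w)=0$ to the total span. The spans of all nodes therefore add up to
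\[
\sum_iL_i(w_i')\ge\sum_iL_i(w_i)+3 .
\]
Apply the induction hypothesis to the $g$ children. Let $\Gamma$ be the union of their sets with $\{w_1,w_2,w_3\}$, let $k$ be the sum of their values of $k$, and let $m$ be one plus the sum of their values of $m$. By minimality, each end of a fork belongs to the triple of its child, so $\Gamma$ is connected. At most one child leads to the island. The forks contribute at most $C_1(g-1)$ to the total span, and \eqref{span} follows.

Apply the claim to the triple $(v,v,v)$, whose span is $0$. If $\chi=0$, then $\Gamma$ is connected, contains $k$ faulty cells, and has size at most $(C_1+3)k$. If $\chi=1$, then $m\ge n-n_0\ge C_1r'$, and \eqref{span} gives $2m\le C_1(k-1)$. So $\Gamma$ contains $k-1\ge2r'$ faulty cells and has size at most $C(k-1)$. Adding at most $Cr'$ cells of the island makes it connected. In both cases we obtain a $\theta$--dense set containing $v$, with $\theta$ independent of $T$. \qed

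\end{document}
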